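# Local universality of β-ensembles at every point of the spectrum

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every β > 0 and every real-analytic potential, we prove that the β-ensemble has a universal microscopic limit at every point of the support of its equilibrium measure. This includes hard edges, multicritical soft edges, interior zeros of the density, and root singularities of the weight. No convexity, one-cut or off-criticality assumption is made, and the rate of convergence is polynomial. In particular, we construct the higher-order Tracy–Widom laws for all β and find their outer tails. The proof combines a rigidity estimate for all Hölder potentials with a comparison principle for log-gases.

## 1. Results

### 1.1 Setting

Let $\Sigma\subset\mathbb R$ be a finite union of nondegenerate closed intervals, possibly unbounded. Fix $\beta>0$. For large $n$, consider the random configuration $X=\sum_i\delta_{x_i}$ with density proportional to
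$$\prod_{i<j}|x_i-x_j|^\beta\prod_{i=1}^n w(x_i)\,e^{-\beta nV(x_i)},\qquad x\in\Sigma^n .$$
Throughout, $\alpha\in(0,\frac12)$ is a fixed exponent, which we may decrease. The positive constants $C,c$ may change from line to line. Our only global assumption is the following.

**(G)** The potential $V:\Sigma\to(-\infty,\infty]$ satisfies $\inf V\le C$ and $V(x)\ge(1+\alpha)\log(1+|x|)-C$, and $e^{-V}$ is locally $\alpha$-Hölder. The weight is a finite product $w(x)=w_0(x)\prod_j|x-p_j|^{a_j}$, with distinct $p_j$, all $a_j>-1$, and $\log w_0$ bounded and $\alpha$-Hölder.

The equilibrium measure $\mu$ minimizes $\iint[V(x)+V(y)-\log|x-y|]\,d\mu\,d\mu$ among probability measures on $\Sigma$. Let $S$ be its support, and write $U_\nu(z)=\int\log|z-y|\,d\nu(y)$. The effective potential is $\zeta=V-U_\mu-c_V$, with $c_V$ chosen so that $\zeta=0$ on $S$. We put $\zeta=\infty$ off $\Sigma$.

Call $x_*\in S$ a *power point* if, possibly after a reflection, $\mu$ has a density near $x_*$ with
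$$\rho(x_*+t)=b\,t^\kappa(1+O(t^\alpha))\quad(t\downarrow0),\qquad b>0,\quad\kappa>-1,$$
and $x_*$ is of one of three types:

- *interior*: $\rho(x_*-t)$ has the same expansion;
- *hard*: $x_*$ is the left endpoint of a component of $\Sigma$;
- *soft*: $\zeta(x_*-t)=\frac{\pi b}{\kappa+1}t^{\kappa+1}(1+O(t^\alpha))$.

Let $a$ be the exponent of $w$ at $x_*$, so $a=0$ unless $x_*$ is some $p_j$. Define
$$\Xi_n=\sum_i\delta_{(bn)^{1/(\kappa+1)}(x_i-x_*)} .$$
At a hard or soft point, let $\lambda_1^{(n)}\le\lambda_2^{(n)}\le\cdots$ be the rescaled particles to the right of $x_*-r_*$, for a small fixed $r_*>0$.

### 1.2 Main theorems

**Theorem 1 (universality).** Assume (G).

1. If $V$ is real-analytic near $x_*\in S$, then $x_*$ is a power point. For some integer $k\ge0$, its exponent is $\kappa=2k$ (interior), $\kappa=k-\frac12$ (hard), or $\kappa=2k+\frac12$ (soft).
2. At every power point, $\Xi_n$ converges in law to a point process $\Xi$ whose law depends only on $\beta,\kappa,a$ and the type. All correlation measures converge vaguely. At a hard or soft point, the $\lambda_j^{(n)}$ converge jointly in law to the ordered points $\lambda_j$ of $\Xi$.
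3. There is $c>0$ such that, for every $m$ and all $t_0<\dots<t_m$ in $[-n^c,n^c]$,
$$d_{TV}\Big(\big(\Xi_n(t_0,t_i]\big)_{i\le m},\big(\Xi(t_0,t_i]\big)_{i\le m}\Big)\le C_m n^{-c}.$$

Theorem 10 extends this to $n$-dependent potentials, including double-scaling limits.

The classical ensembles identify three of the limits, up to dilation.

- For an interior point with $\kappa=a=0$, $\Xi$ is $\mathrm{Sine}_\beta$ [VV].
- For a soft point with $\kappa=\frac12$ and $a=0$, it is the spectrum of the stochastic Airy operator [RRV].
- For a hard point with $\kappa=-\frac12$, it is the spectrum of the stochastic Bessel operator with parameter $2(a+1)/\beta-1$ [RR].

Every even interior exponent and every soft exponent $2k+\frac12$ occurs for a polynomial $V$. Examples are the equilibrium densities proportional to $x^{2k}\sqrt{4-x^2}$ and $(x+2)^{2k}\sqrt{4-x^2}$.

**Theorem 2 (rigidity).** Under (G) alone, for all $L>0$,
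$$\mathbb P\Big(\sup_y\big|(X-n\mu)(-\infty,y]\big|>L\Big)\le n^Ce^{-cL/\log n}.$$

**Theorem 3 (tails).** At a soft point, as $s\to\infty$,
$$\log\mathbb P(\lambda_1\le-s)=-\frac{\beta\pi}{\kappa+1}s^{\kappa+1}+O(\log s).$$

### 1.3 Earlier work and what is new

Holcomb and Moreno Flores [HM] showed that the β-Jacobi ensemble has the soft and hard edge limits found in [RRV, RR]. Beyond the classical ensembles, the best results known to me are the following.

**Regular bulk points and soft edges.** Universality is due to Bourgade–Erdős–Yau [BEY1, BEY2], Erdős–Yau [EY], Krishnapur–Rider–Virág [KRV], Shcherbina [Sh], Bekerman–Figalli–Guionnet [BFG] and Bekerman [Be]. These results need at least $C^4$ potentials, analytic ones in the multi-cut case, and a globally regular equilibrium measure. Rigidity under global regularity is proved in [BEY2, BMP, Li]. Recent work characterizes $\mathrm{Sine}_\beta$ and $\mathrm{Airy}_\beta$ by loop equations for rational β [BH], and $\mathrm{Sine}_\beta$ by the DLR equations [As].

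**Hard edges.** Rider and Waters [RW] treat $\beta\ge1$ and polynomial $V$ with $V(x^2)$ uniformly convex. Kwak [Kw] obtains sharp operator couplings for that class, including $\beta<1$.

**Singular points.** For $\beta=2$, Riemann–Hilbert methods give Painlevé kernels at quadratic interior zeros [BI, CK] and at edges with $\kappa=\frac52$ [CV]; see also [CIK]. For general β, [KRV] conjectured a limiting operator at multicritical edges. Baslingker [Ba] showed that it is inconsistent with the $\beta=2$ tails.

To my knowledge, even the existence of a limit at these singular points was open for general β. Theorem 1 proves existence and universality at all of them. It also removes convexity at the hard edge, and global regularity at every point. For instance, it gives $\mathrm{Sine}_\beta$ at any point with $a=0$ near which the density is positive and Hölder. We do not give an operator description of the new processes, and our rates are not optimal.

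### 1.4 Method

We show that two log-gases that agree on a mesoscopic window have nearly the same law at its centre. Comparing sizes $n$ and $n'\in[n,2n]$ then produces the limit, so no solvable model is needed.

As in [BEY1], we condition on the particles outside the window. We displace one gas by the harmonic extension of the difference between the two exterior counting functions, plus a barrier. The displaced gas nearly dominates the other, although the displacement vanishes at the centre.

Changes of variables for β-ensembles appear in [Sh, BFG], and a maximum principle for log-gases is used in [EY]. The logarithmic cutoff in Lemma 8 is that of the Mermin–Wagner argument. The rigidity proof combines Ameur's use of Lagrange polynomials [Am] with an idea behind Blatt's discrepancy theorem [Bl].

## 2. Rigidity

The constants in this section depend only on $\beta,\Sigma,w$ and the bounds in (G). Write $U=U_\mu$.

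**Lemma 4.** We have $S\subset[-C,C]$, $\zeta=0$ on $S$, and $\zeta(x)\ge\max(0,\alpha\log|x|-C)$. Moreover $\mu(B(z,r))\le Cr^\alpha$. The function $U$ is uniformly Hölder on $\mathbb C$, and $\zeta$ is uniformly Hölder on a fixed-size neighbourhood of $S$ in $\Sigma$.

*Proof.* The minimal energy is bounded, and the energy kernel is at least $c(V(x)+V(y))-C$. The Euler–Lagrange conditions [ST, Theorem I.1.3] say that $\zeta\le0$ on $S$ and $\zeta\ge0$ quasi-everywhere on $\Sigma$. Here $c_V$ is the minimal energy minus $\int V\,d\mu$. It follows that $V\le C$ on $S$, that $S$ is bounded, and that $|c_V|\le C$. An interval is not thin at any of its points, so $\zeta\ge0$ everywhere. The growth bound follows from (G).

Let $x\in S$. Up to reflection, $[x,x+c]\subset\Sigma$, and on this interval
$$U(y)-U(x)\le V(y)-V(x)\le C|y-x|^\alpha .$$
The maximum principle in the slit disc $B(x,c)\setminus[x,x+c]$ gives $U(z)-U(x)\le C\operatorname{Re}(x-z)^\alpha$. Jensen's formula then gives $\mu(B(x,r))\le Cr^\alpha$, which implies that $U$ is Hölder. ∎

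**Lemma 5.** For every Borel set $B$,
$$\mathbb E X(B)\le n^C\int_Bw\,e^{-\beta n\zeta}.\tag{1}$$
For each $A>0$ and every interval $B\subset\Sigma\cap[-A,A]$ of length at least $n^{-A}$,
$$\mathbb P(X(B)\ge1)\ge n^{-C_A}e^{-\beta n\sup_B\zeta}.\tag{2}$$

*Proof of Lemma 5 and Theorem 2.* Put
$$h(z)=\sum_i\log|z-x_i|-nU(z),\qquad h_j(z)=\sum_{i\ne j}\log|z-x_i|-nU(z).$$
These functions are subharmonic off $S$, with $h(\infty)=0$ and $h_j(\infty)=-\infty$. Their suprema $M$ and $M_j$ over $\mathbb C$ are therefore attained on $S$, and $M\ge0$.

Let $r_0=n^{-K}$ with $K$ large. Then $nU$ oscillates by at most 1 on discs of radius $r_0$, and $n\zeta\le1$ at points of $\Sigma$ within $r_0$ of $S$. For $t\ge0$ we claim that
$$h_j(x)\ge M_j-t\quad\Longrightarrow\quad h_j(z)\ge h_j(x)-2\ \text{ for }|z-x|\le r_0e^{-t}/12.\tag{3}$$
Indeed, the polynomial $Q(z)=\prod_{i\ne j}(z-x_i)$ satisfies $|Q|\le e^{t+1}|Q(x)|$ on $B(x,r_0)$. The Schwarz lemma gives $|Q(z)|\ge|Q(x)|/2$ on the smaller disc.

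*One-particle estimates.* Given the other particles, $x_j$ has density $Z_j^{-1}we^{\beta(h_j-n\zeta)}$. Apply (3) with $t=0$ at a maximum of $h_j$ in $S$, and use $\int we^{-\beta n\zeta}\le C$. This gives
$$n^{-C}e^{\beta M_j}\le Z_j\le Ce^{\beta M_j}.\tag{4}$$
This proves (1), and also $\mathbb P(h_j(x_j)<M_j-t)\le n^Ce^{-\beta t}$. Together with the growth of $\zeta$, it shows that for $0\le t\le n$, with probability at least $1-n^Ce^{-\beta t}$,
$$|x_j|\le C\quad\text{and}\quad h_j(x_j)\ge M_j-t\qquad\text{for all }j.\tag{5}$$

*Bounding the potential.* Assume (5) and put $r=r_0e^{-t}/12$. Since $M\le M_j+C$, (3) gives $h\ge M-H$ on each circle $|z-x_j|=r$, where $H=2t+C\log n$.

Away from the particles, $h$ is superharmonic, including at infinity. Hence $h\ge M-H$ outside these discs. Evaluating at infinity gives $M\le H$, so
$$|h|\le H\quad\text{outside }\bigcup_jB(x_j,r).\tag{6}$$

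*Bounding the discrepancy.* Let $D(y)=(X-n\mu)(-\infty,y]$. In the upper half-plane, $\mathfrak h(z)=\int D(y)(z-y)^{-1}dy$ has real part $h$. Also, $-\operatorname{Im}\mathfrak h/\pi$ is the Poisson integral of $D$.

By (6), $|\mathfrak h'(x+iy)|\le CH/y$ for $y\ge2r_0$. Since $|\mathfrak h(x+in)|\le C$, integration gives $|\mathfrak h(x+2ir_0)|\le CH\log n$.

Now evaluate the Poisson integral at $x\pm\sqrt{r_0}+2ir_0$. Since $X$ is a positive measure and $|D|\le n$,
$$|D(x)|\le CH\log n+n\mu\big(B(x,2\sqrt{r_0})\big)+Cn\sqrt{r_0}\le CH\log n$$
for $K$ large. Taking $t=cL/\log n$ proves Theorem 2. The cases $L\le C\log^2n$ and $L>n$ are trivial.

*The lower bound.* Take $K>A+2$ and $t=C\log n$. With probability at least $\frac12$, (3), (5) and (6) give $M_1\le C\log n$, and $h_1\ge-C\log n$ on at least half of $B$. These two properties depend only on $x_2,\dots,x_n$. The conditional density of $x_1$ and (4) now give (2). ∎

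## 3. Locality

Let $\varepsilon>0$ be small in terms of β, and put $\Omega=[-2/\varepsilon,2/\varepsilon]$. There are two cases:

- *two-sided*: $\Gamma=\{\varepsilon/2\le|y|\le2/\varepsilon\}$ and $I=(-1,1)$;
- *one-sided*: $\Gamma=[\varepsilon/2,2/\varepsilon]$ and $I=(0,1)$.

In this section a *gas* $X$ has a fixed finite number of particles, with density
$$p(x)\propto\Delta(x)^\beta\prod_iW(x_i),\qquad \Delta(x)=\prod_{i<j}|x_i-x_j|.$$
It comes with a *background* $\nu$, a finite compactly supported measure with continuous potential. Write $D_X(y)=(X-\nu)(-\infty,y]$.

We consider two gases $X,\tilde X$, possibly of different sizes, satisfying the following.

**(A1)** $\nu=\tilde\nu$ on $\Omega$. On $\Gamma$ this measure has a density $\rho\ge\varepsilon^{-200}$.

**(A2)** For one function $\omega\ge0$, on $\Omega$,
$$W=\omega\, e^{-\beta U_\nu+O(\varepsilon/\nu(\Omega))},\qquad \tilde W=\omega\, e^{-\beta U_{\tilde\nu}+O(\varepsilon/\nu(\Omega))},$$
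with implied constants 1. On $\Gamma$, the functions $\log\rho$ and $\log\omega$ are $C^3$, and their first three derivatives are bounded by $\varepsilon^{-4}$.

**(A3)** Each gas is rigid with probability at least $1-\delta$. Here *rigid* means that $\sup|D|\le L$ and, in the one-sided case, that $[-1,-\varepsilon]$ contains no particle. We assume $1\le L\le\varepsilon^{-1/8}$ and $\delta\le\varepsilon$.

Denote the rigidity events by $\mathcal R,\tilde{\mathcal R}$. No smoothness is assumed near the origin. Constants in this section depend only on β.

**Proposition 6.**

(a) For $t_0<\dots<t_m$ in $[-\varepsilon,\varepsilon]$, the laws of $(X(t_0,t_i])_{i\le m}$ and $(\tilde X(t_0,t_i])_{i\le m}$ are within $(CL)^{m+3}\varepsilon^c$ in total variation.

(b) In the one-sided case, for every monotone event $A$ of $(X(-1,t])_{|t|\le\varepsilon}$,
$$\mathbb P(A)\le e^{C\varepsilon^{1/4}}\tilde{\mathbb P}(A)+2\delta .$$

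We use the operator and quadratic form
$$\Lambda g(x)=\mathrm{p.v.}\!\int\frac{g(x)-g(y)}{(x-y)^2}dy,\qquad \mathcal E(g)=\int g\,\Lambda g=\frac12\iint\frac{(g(x)-g(y))^2}{(x-y)^2}dx\,dy .$$
For compactly supported $g\in C^3$, put $f_g(x)=\int\log|x-y|\,g'(y)\,dy$. Then $f_g'=\Lambda g$.

For $I=(l,1)$, the Poisson kernel of $\Lambda$ is
$$P(x,y)=\frac1{\pi|x-y|}\sqrt{\frac{(x-l)(1-x)}{(y-l)(y-1)}},\qquad x\in I,\ y\notin I .$$
It is a probability density in $y$. If a bounded function $G$ on $\mathbb R\setminus I$ is extended by $G(x)=\int P(x,y)G(y)\,dy$, then $G$ is smooth in $I$ and $\Lambda G=0$ there. This is M. Riesz's formula [La, Chapter I].

### 3.1 Moving the background

**Lemma 7.** Let $g$ be supported in $\Gamma\cap\{\varepsilon\le|y|\le1/\varepsilon\}$, with $\|g\|_{C^3}\le\varepsilon^{-20}$. There is an increasing diffeomorphism $T$, equal to the identity off $\operatorname{supp}g$, such that
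$$\|T-\mathrm{id}\|_{C^3}\le\varepsilon^{100},\qquad \nu(-\infty,Ty]=\nu(-\infty,y]-g(y).$$
The configuration $Z=T^{-1}X$ satisfies $D_Z=D_X\circ T-g$. At every $z$ with $\sup|D_z|\le\varepsilon^{-20}$, its density is
$$q(z)=p(z)\exp\Big(Y_g(z)-\tfrac\beta2\mathcal E(g)+O(\varepsilon)\Big),\tag{7}$$
where
$$Y_g(z)=\beta\int f_g\,d(z-\nu)+\int g'\log(\omega\rho^{\beta/2-1}).$$

*Proof.* Let $Ty$ be the image of $y$ under the flow of the vector field $1/\rho$ for time $-g(y)$. We have $\|1/\rho\|_{C^3(\Gamma)}\le C\varepsilon^{188}$. The chain rule gives $\|T-\mathrm{id}\|_{C^3}\le C\varepsilon^{188}(\varepsilon^{-20})^4$. The map $T$ pushes $\nu_g=\nu-g'(y)\,dy$ forward to $\nu$.

Put
$$k(x,y)=\log\frac{Tx-Ty}{x-y},\qquad \phi=\Big(1-\frac\beta2\Big)\log T'+\log\frac{\omega\circ T}{\omega},$$
with $\phi=0$ off $\Gamma$. Then
$$U_\nu(Tx)-U_\nu(x)=\int k(x,y)\,d\nu_g(y)-f_g(x).$$
Insert this in $q(z)=p(Tz)\prod_i T'(z_i)$. At most $2\nu(\Omega)$ particles lie in $\Omega$, so the errors in (A2) sum to $O(\varepsilon)$. Identifying $z$ with its counting measure,
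$$\log\frac qp=\beta\int f_g\,dz-\frac\beta2\iint k\,d\nu_g^{\otimes2}+\int\phi\,d\nu_g+\frac\beta2\iint k\,d(z-\nu_g)^{\otimes2}+\int\phi\,d(z-\nu_g)+O(\varepsilon).$$

We have $|\partial_x\partial_yk|\le C\varepsilon^{100}$. For $y\notin\Omega$, this derivative is $O(\varepsilon^{100}y^{-2})$ and vanishes unless $|x|\le1/\varepsilon$. Thus $\iint|\partial_x\partial_yk|\le C\varepsilon^{98}$. Also $\int|\phi'|\le C\varepsilon^{95}$. The primitive of $z-\nu_g$ is bounded by $2\varepsilon^{-20}$. Integration by parts shows that the last two integrals are $O(\varepsilon)$.

Since $T$ pushes $\nu_g$ to $\nu$, and $T'=(\rho-g')/(\rho\circ T)$, the deterministic terms are
$$\iint k\,d\nu_g^{\otimes2}=2\int f_g\,d\nu+\mathcal E(g),\qquad \int\log\frac{\omega\circ T}\omega\,d\nu_g=\int g'\log\omega,$$
$$\int\log T'\,d\nu_g=\int_\Gamma\big[(\rho-g')\log(\rho-g')-\rho\log\rho\big]=-\int g'\log\rho+O(\varepsilon).$$
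Substitution gives (7). ∎

### 3.2 The phase is nearly uniform

In the two-sided case, the exterior particles shift the counting function at the centre. This shift is measured by
$$\theta(X)=\int_{|y|>1}P(0,y)D_X(y)\,dy .$$
An integer shift only relabels particles, so what matters is $\theta$ modulo 1.

**Lemma 8.** In the two-sided case, the Wasserstein-1 distance between $\theta(X)\bmod1$ and the uniform law on $\mathbb R/\mathbb Z$ is at most $C\varepsilon^c$.

*Proof.* Fix a smooth $0\le\chi\le1$, supported in $[-1,1]$ and equal to 1 on $[-\frac12,\frac12]$. Let $g(y)$ be the multiple of $\chi(\log|y|/\log\varepsilon^{-1})$ for which $\int P(0,y)g(y)\,dy=1$. The multiplier lies in $[1,2]$, and $\|g\|_{C^3}\le C\varepsilon^{-3}$. The substitution $y=\pm e^u$ gives $\mathcal E(g)\asymp1/\log\varepsilon^{-1}$.

Put $v=1/(\beta\mathcal E(g))$ and $s=vY_g$. Let $\gamma$ be the centred Gaussian density of variance $v$. Note that
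$$Y_g(z)=-\beta\int D_z\,\Lambda g-\int g\,\big(\log(\omega\rho^{\beta/2-1})\big)' .$$
In particular $|s(X)|\le\varepsilon^{-6}$ on $\mathcal R$.

For $|t|\le2\varepsilon^{-6}$, apply Lemma 7 to $tg$, obtaining $Z_t$ with density $q_t$. Formula (7) becomes
$$q_t=e^{O(\varepsilon)}\,p\,\gamma(s-t)/\gamma(s).$$
On $\mathcal R$, the identity $D_{Z_t}=D_X\circ T-tg$ gives
$$\theta(Z_t)=\theta(X)-t+O(\varepsilon^{10}),\qquad s(Z_t)=s(X)+t+O(\varepsilon^{10}).$$
To bound the errors, change variables by $T$. This map is $\varepsilon^{100}$-close to the identity, $P(0,\cdot)$ has only inverse square-root singularities, and $\|\Lambda g\|_{C^1}\le C\varepsilon^{-3}$.

Let $\varphi:\mathbb R/\mathbb Z\to[0,1]$ be 1-Lipschitz, and write $\theta=\theta(X)$, $s=s(X)$. Then
$$\begin{aligned}\mathbb E[1_{\mathcal R}\,\varphi(\theta)\gamma(s+t)]&\le\mathbb E[1_{\mathcal R}\,\varphi(\theta(Z_t)+t)\,\gamma(s(Z_t))]+C\varepsilon^{10}\\&\le e^{C\varepsilon}\,\mathbb E[\varphi(\theta+t)\gamma(s-t)]+C\varepsilon^{10}.\end{aligned}$$
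Integrate over $|t|\le2\varepsilon^{-6}$. The periodization of $\gamma$ is $1+O(e^{-2\pi^2v})=1+O(\varepsilon^c)$. Hence $\mathbb E\varphi(\theta)\le\int_0^1\varphi+C\varepsilon^c$. Kantorovich duality finishes the proof. ∎

### 3.3 Comparison given the exteriors

Let $\xi,\tilde\xi$ be the restrictions of the two gases to $\{|y|\ge1\}$, and let $\mathbb P_\xi,\tilde{\mathbb P}_{\tilde\xi}$ be the conditional laws. Fix an integer $d$, with $d=0$ in the one-sided case. Define the *heights*
$$N(y)=X(-\infty,y]-X(-\infty,-1]+d,\qquad \tilde N(y)=\tilde X(-\infty,y]-\tilde X(-\infty,-1].$$
Let $F,\tilde F$ be the primitives of $\nu,\tilde\nu$ vanishing at $-1$. They agree on $\Omega$. Put $H=N-F$ and $\tilde H=\tilde N-\tilde F$. On $\{|y|\ge1\}$ these functions are determined by the exteriors.

In the two-sided case assume that
$$\Big|\int_{|y|>1}P(0,y)(\tilde H-H)(y)\,dy\Big|\le\eta_0\le1.\tag{8}$$
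In the one-sided case put $\eta_0=0$. Let $\eta=\eta_0+L\sqrt\varepsilon$.

**Lemma 9.** Let $A,B$ be events of the height restricted to $[-\varepsilon,\varepsilon]$. Suppose $A$ is preserved by lowering the height and $B$ by raising it. Then
$$\mathbb P_\xi(A\cap\mathcal R)\,\tilde{\mathbb P}_{\tilde\xi}(B\cap\tilde{\mathcal R})\le e^{CL\eta}\,\tilde{\mathbb P}_{\tilde\xi}(A)\,\mathbb P_\xi(B).\tag{9}$$

We use the four functions theorem [KR, Theorem 2.1]. It states that if nonnegative measurable functions on a Euclidean space satisfy $f_1(x)f_2(z)\le f_3(x\vee z)f_4(x\wedge z)$ for all $x,z$, then $\int f_1\int f_2\le\int f_3\int f_4$. Here $\vee$ and $\wedge$ act coordinatewise.

*Proof.* We may assume that both exteriors extend to rigid configurations. Then $|d|\le5L$, by (8) in the two-sided case. Rigid configurations therefore satisfy $|H|\le7L$ and $|\tilde H|\le2L$.

**Step 1: the displacement.** On $\{|y|\ge1\}$ put
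$$G=\tilde H-H+C_1L\,1_{\{|y|\le1+\varepsilon\}}.$$
In the one-sided case also put $G=0$ on $(-1,0]$. Extend $G$ to $I$ by the Poisson kernel.

For $x\in I$ with $|x|\ge1-5\varepsilon$, the kernel $P(x,\cdot)$ gives mass at least $c$ to $\{1\le|y|\le1+\varepsilon\}$. We can therefore fix $C_1$ so that
$$G\ge9L\quad\text{on }I\cap\{|y|\ge1-5\varepsilon\}.\tag{10}$$
Also $|G|\le CL$. Differentiating the kernel gives $|G^{(j)}(y)|\le CL\operatorname{dist}(y,\partial I)^{-j}$ in $I$, for $j\le3$.

In the two-sided case, (8) gives $|G(0)|\le C\eta$. In the one-sided case, $G(y)/\sqrt y$ and its first three derivatives are $O(L)$ on $(0,\frac12]$. In both cases it follows that
$$|G(y)|\le C\eta(1+|y|/\varepsilon)^{1/2}\ \text{ on }\mathbb R,\qquad |G^{(j)}|\le C\eta\varepsilon^{-j}\ \text{ on }I\cap\{\varepsilon\le|y|\le5\varepsilon\}.$$

Take a smooth cutoff $0\le\chi\le1$, supported in $I\cap\{\varepsilon\le|y|\le1-\varepsilon\}$ and equal to 1 on $I\cap\{2\varepsilon\le|y|\le1-2\varepsilon\}$, with $\chi^{(j)}=O(\varepsilon^{-j})$. Put $g=\chi G$. Then $\|g\|_{C^3}\le CL\varepsilon^{-3}$. Splitting the integral defining $\Lambda g(y)$ at distance $\varepsilon$ from $y$ gives
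$$|\Lambda g(y)|\le C\eta/\varepsilon\qquad(|y|\le4\varepsilon).\tag{11}$$

Apply Lemma 7 to $\tilde X$ and $g$. The resulting configuration $Z$ has height
$$N_Z=\tilde F+\tilde H\circ T-g .$$
This equals $\tilde N$ on $[-\varepsilon,\varepsilon]$ and on $\{|y|\ge1\}$. It thus suffices to prove (9) with $Z$ in place of $\tilde X$, calling $Z$ rigid when $\tilde X$ is.

For rigid $X$ and $Z$, both heights are within $CL$ of $F$ on $[-1,1]$. By (10),
$$N-N_Z=H-\tilde H\circ T+g\ge0\quad\text{on }I\cap\{1-5\varepsilon\le|y|\le1-2\varepsilon\}.\tag{12}$$

**Step 2: freezing the boundary particles.** Label each particle by the value to which the height jumps there. Let $j_1=\lfloor F(1-4\varepsilon)\rfloor$. Let $j_0=\lfloor F(-1+4\varepsilon)\rfloor$ in the two-sided case and $j_0=0$ in the one-sided case. Call the labels in $J=\{j_0+1,\dots,j_1\}$ *free*, and all others *frozen*.

Since $\varepsilon\rho\gg L$ on $\Gamma$, rigid configurations $X,Z$ have the following properties.

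- The free particles lie in $|y|<1-3\varepsilon$. In the one-sided case they also lie in $y>-\varepsilon$.
- The frozen particles lie in $|y|>1-5\varepsilon$.
- The particle with label $j_1+1$ lies in $(1-5\varepsilon,1-3\varepsilon)$. In the two-sided case, the one with label $j_0$ lies in the mirror image of this interval.

Fix frozen particles for $X$ and $Z$ that are compatible with rigidity. They confine the free particles to intervals $(l_X,r_X)$ and $(l_Z,r_Z)$, where $l_X=l_Z=-1$ in the one-sided case. By (12),
$$l_X\le l_Z,\qquad r_X\le r_Z .$$
Hence, if $x,z$ are admissible ordered vectors of free particles, then $x\wedge z$ is admissible for $X$ and $x\vee z$ is admissible for $Z$.

Write $X_{\rm fr},Z_{\rm fr}$ for the frozen configurations, and set
$$\Phi=U_{Z_{\rm fr}}-U_{X_{\rm fr}}+U_\nu-U_{\tilde\nu}+f_g .$$
By (A2) and (7), as functions of the free particles the two densities are
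$$p(x)\propto\Delta(x)^\beta\prod_{i\in J}\omega_1(x_i)\,e^{O(\varepsilon)},\qquad q(z)\propto\Delta(z)^\beta\prod_{i\in J}\big[\omega_1(z_i)e^{\beta\Phi(z_i)}\big]e^{O(\varepsilon)},\tag{13}$$
where $\omega_1=\omega e^{\beta(U_{X_{\rm fr}}-U_\nu)}$ and each error factor occurs once. The second formula holds whenever the discrepancy is at most $\varepsilon^{-20}$.

**Step 3: $\Phi$ is almost increasing.** Put $\tau(i)=(i-j_1)_+-(j_0-i)_+$. Then $\tau(N)$ is a primitive of $X_{\rm fr}$, and similarly for $Z$. The function
$$Q=\tau(N)-\tau(N_Z)-F+\tilde F$$
is $O(L)$ and vanishes on $(l_Z,r_X)$. For $y$ in this interval, integration by parts gives
$$\Phi'(y)=\int\frac{Q(t)}{(y-t)^2}\,dt+\Lambda g(y).$$

If $|y|\le4\varepsilon$, the integral is $O(L)$. So (11) gives $|\Phi'(y)|\le C\eta/\varepsilon$.

If $y\in I$ and $4\varepsilon\le|y|\le1-3\varepsilon$, then $g=G$ near $y$ and $\Lambda G(y)=0$. Therefore
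$$\Phi'(y)=\int\frac{\Psi(t)}{(y-t)^2}\,dt,\qquad\Psi=Q+G-g .$$
We check the sign of $\Psi$ region by region.

- For $|t|\ge1$, we have $Q=H-\tilde H$. So $\Psi\ge0$ by the definition of $G$.
- For $t\in I$ with $|t|\ge1-2\varepsilon$, we have $Q=N-N_Z$. So $\Psi=H-\tilde H\circ T+G\ge0$ by (10).
- For $t\in I$ with $2\varepsilon\le|t|\le1-2\varepsilon$, we have $\Psi=Q$. This vanishes if $|t|\le1-5\varepsilon$, and is otherwise nonnegative by (12).
- For $|t|\le2\varepsilon$, we have $|\Psi|\le|G|\le C\eta$.
- In the one-sided case, $\Psi=0$ on $(-1,0]$.

It follows that
$$\Phi'(y)\ge-\frac{C\eta\varepsilon}{\varepsilon^2+y^2}\tag{14}$$
whenever $z_i<y<x_i$ for some $i\in J$ and some rigid $x,z$.

**Step 4: the lattice inequality.** Ordered vectors satisfy $\Delta(x)\Delta(z)\le\Delta(x\wedge z)\Delta(x\vee z)$. To see this, consider a pair $i<j$. Up to exchanging $x$ and $z$, the only nontrivial case is $x_i\le z_i<z_j\le x_j$, and then
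$$(z_j-x_i)(x_j-z_i)-(x_j-x_i)(z_j-z_i)=(x_j-z_j)(z_i-x_i)\ge0 .$$

Let $x,z$ be rigid, and put $\mathcal N(y)=\#\{i\in J:z_i\le y<x_i\}$. On $[-1,1]$ we have $\mathcal N\le|N_Z-N|\le CL$. Replacing $z$ by $x\vee z$ lowers the height by $\mathcal N$, so (13) also applies at $x\vee z$. By (14),
$$\sum_{i\in J}\big[\Phi(z_i)-\Phi(x_i\vee z_i)\big]=-\int\Phi'\mathcal N\le CL\eta .$$
Consequently
$$p(x)q(z)\le e^{CL\eta}\,q(x\vee z)\,p(x\wedge z).$$

On $[-\varepsilon,\varepsilon]$, each height equals $j_0$ plus the counting function of the free particles. Thus $x\in A$ implies $x\vee z\in A$, and $z\in B$ implies $x\wedge z\in B$. Apply the four functions theorem to
$$f_1=p1_{A\cap\mathcal R},\qquad f_2=q1_{B\cap\tilde{\mathcal R}},\qquad f_3=e^{CL\eta}q1_A,\qquad f_4=p1_B .$$
The resulting inequality is trivial for frozen particles incompatible with rigidity. Integrating over the frozen particles in $(-1,1)$ gives (9). ∎

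### 3.4 Proof of Proposition 6

In the one-sided case $L\eta\le\varepsilon^{1/4}$. Integrate (9) over independent exteriors, taking one of $A,B$ to be the whole space. This, and the same argument with the gases exchanged, gives (b).

For (a), consider first the two-sided case. Modulo 1, the integral in (8) equals $\theta(\tilde X)-\theta(X)$ plus a deterministic constant. By Lemma 8 and Markov's inequality, we can couple the exteriors and choose $d=d(\xi,\tilde\xi)$ so that (8) holds with $\eta_0=\varepsilon^c$, except with probability $C\varepsilon^c$. In the one-sided case, use any coupling.

For each successful pair of exteriors, apply Lemma 9 in both directions. When exchanging the gases, subtract $d$ from both heights. The conditional joint distribution functions of $(N(t_i))_{i=0}^m$ and $(\tilde N(t_i))_{i=0}^m$ then differ by at most
$$\varrho=CL\eta+\mathbb P_\xi(\mathcal R^c)+\tilde{\mathbb P}_{\tilde\xi}(\tilde{\mathcal R}^c).$$
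So each point probability differs by at most $2^{m+1}\varrho$. On the rigidity events these vectors take at most $(CL)^{m+1}$ values. Their conditional laws are therefore within $(CL)^{m+1}\varrho$ in total variation.

Height increments do not depend on $d$. Averaging over the coupling proves (a). ∎

## 4. A general convergence theorem

A *local model* is a triple $(\rho_*,\zeta_*,a)$, with $0\le\rho_*\in L^{1+\alpha}_{\rm loc}(\mathbb R)$, $\zeta_*:\mathbb R\to[0,\infty]$ and $a>-1$. We require that, for some $\kappa>-1$ and all large positive $u$, $\rho_*$ is $C^3$ and
$$\zeta_*(u)=0,\qquad\rho_*(u)\asymp|u|^\kappa,\qquad(\log\rho_*)^{(j)}(u)=O(|u|^{-j})\quad(j=1,2,3).$$
For large negative $u$, we require either the same conditions (two-sided), or $\rho_*(u)=0$ and $\zeta_*(u)\ge|u|^\alpha$ (one-sided).

Let $V_n$ satisfy (G) uniformly, with $\Sigma$ and $w$ fixed. We say that this sequence *has the given model at $x_*$* if $w$ has exponent $a$ there, and there are scales $0<\ell_n\le n^{-\alpha}$ such that, for large $n$,
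$$\big\|n\ell_n\rho_n(x_*+\ell_n\,\cdot)-\rho_*\big\|_{L^{1+\alpha}}+\big\|n\zeta_n(x_*+\ell_n\,\cdot)-\zeta_*\big\|_\infty\le n^{-\alpha}.\tag{15}$$
The norms are taken on $[-n^\alpha,n^\alpha]$, with $\infty-\infty=0$. The equilibrium measure $\mu_n$ is required to have a density $\rho_n$ on the corresponding window. Put $\Xi_n=\sum_i\delta_{(x_i-x_*)/\ell_n}$.

**Theorem 10.** Under these assumptions, $\Xi_n$ converges in law to a point process $\Xi$ depending only on β and the model. The limit has infinitely many points and no fixed atoms. All correlation measures converge vaguely, and the rate in Theorem 1(3) holds.

*Proof.* Take two ensembles with the same model, of sizes $n$ and $n'\in[n,2n]$. They may come from different sequences. Put
$$\varepsilon=n^{-\sigma},\qquad R=\varepsilon^{-K},$$
where $K\ge2$ satisfies $K(\kappa+1)>201+|\kappa|$, and $\sigma>0$ is then chosen small. In both ensembles use the coordinate $y=u/R$, where $u$ is the rescaled position.

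As background take $R\rho_*(Ry)\,dy$ on $\Omega$. Off $\Omega$, take the ensemble's own rescaled equilibrium measure, multiplied by its number of particles. Put $\omega(y)=|y|^ae^{-\beta\zeta_*(Ry)}$.

On $\Gamma$ the background density is at least $cR^{\kappa+1}\varepsilon^{|\kappa|}\ge\varepsilon^{-200}$. The first three derivatives of its logarithm, and of $\log\omega$, are $O(\varepsilon^{-3})$. This gives (A1) and the smoothness in (A2).

By (15) and Hölder's inequality, modifying the background changes its primitive, and its potential on $\Omega$, by at most $n^{-c}\varepsilon^{-C}$. Here $c,C$ do not depend on $\sigma$. The same bound holds for the logarithmic errors made in replacing the effective potential by $\zeta_*$, and $w$ by a multiple of $|y|^a$. Since $\nu(\Omega)\le\varepsilon^{-C}$, (A2) holds for small $\sigma$, after multiplying each weight by a constant.

Theorem 2 and (1) give (A3) for any $\log^3n\le L\le\varepsilon^{-1/8}$, with
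$$\delta=n^Ce^{-cL/\log n}+e^{-n^c}.\tag{16}$$

Take $L=\log^3n$. The interval $|y|\le\varepsilon$ contains $|u|\le n^\sigma$. By Proposition 6(a), the count vectors of the two ensembles with endpoints in $[-n^\sigma,n^\sigma]$ are within $C_mn^{-c}$ in total variation. Summing along $n,2n,4n,\dots$ gives the same bound for all $n'\ge n$.

Thus the count vectors converge at the stated rate, and their limits depend only on β and the model. In particular $(\Xi_n)$ is tight. Any two subsequential limits have the same count distributions for endpoints outside a countable set, so they coincide. Call the limit $\Xi$.

For fixed $t$ and all $n'\ge n$,
$$\mathbb P(\Xi_{n'}(t-h,t+h]>0)\le\mathbb P(\Xi_n(t-h,t+h]>0)+Cn^{-c}.$$
Let $n'\to\infty$, then $h\to0$, then $n\to\infty$. This shows that $\Xi$ has no fixed atoms. The limiting count vectors are therefore those of $\Xi$, for all endpoints.

The rate and Theorem 2 show that $\Xi(0,n^\sigma]=\int_0^{n^\sigma}\rho_*+O(\log^3n)$ with probability tending to 1. So $\Xi$ has infinitely many points.

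Finally, the count in a fixed interval is at most the number of particles, and is $O(\log^3n)$ except with probability $n^{-c\log n}$. Its $j$th moments at sizes $n$ and $n'\in[n,2n]$ therefore differ by at most $C_jn^{-c}$. All moments are thus bounded uniformly in $n$. Uniform integrability gives convergence of the correlation measures. ∎

**Example (two cuts merging).** Let $V_n=x^4/8-(2+s\ell_n^2)x^2/4$, with $\ell_n=(\pi/n)^{1/3}$ and $w=1$. The explicit quartic equilibrium measure satisfies (15) at the origin. For $s\le0$ the model is $\rho_*=u^2-s/2$, $\zeta_*=0$. For $s>0$ it is
$$\rho_*=|u|\,(u^2-s)_+^{1/2},\qquad\zeta_*=\tfrac\pi3(s-u^2)_+^{3/2}.$$
Theorem 10 therefore gives, for every β, the analogue of the Painlevé II transition of [BI, CK].

## 5. Proofs of Theorems 1 and 3

### Analytic potentials

The classification in Theorem 1(1) is classical; see [DKM]. We include a local proof.

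Take $x_*=0$ and put $m(z)=\int(z-x)^{-1}d\mu(x)$. Let $\psi$ be smooth and supported near 0, with $\psi(0)=0$. Stationarity of the energy under $x\mapsto x+t\psi(x)$ gives
$$\iint\frac{\psi(x)-\psi(y)}{x-y}\,d\mu\,d\mu=2\int V'\psi\,d\mu .$$
Use $\psi(x)=\chi(x)x/(z-x)$, where $\chi$ is a cutoff equal to 1 near 0. Up to functions analytic near $z=0$, the two sides are $zm^2$ and $2zV'm$. So $z(m-V')^2$ extends analytically near 0 and is real on the real axis. It is not identically zero, because $0\in S$.

Hence $m-V'=c_0z^\kappa(1+O(z))$ in the upper half-plane, with $2\kappa$ an integer and $2\kappa\ge-1$. On each side of 0 the boundary values are either real or purely imaginary, and $\rho=-\operatorname{Im}m/\pi$. At least one side carries mass. After a reflection, $c_0=-i\pi b$ with $b>0$.

If $\kappa$ is an integer, the density on the left is $b\cos(\pi\kappa)|x|^\kappa(1+O(x))$. So $\kappa$ is even and the point is interior.

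Otherwise there is no mass immediately to the left. If 0 is an endpoint of $\Sigma$, the point is hard. If not, then on the left
$$\zeta'(x)=V'(x)-m(x)=-\pi b\sin(\pi\kappa)|x|^\kappa(1+O(x)).$$
Since $\zeta\ge0$, we must have $\sin\pi\kappa=1$. The point is then soft, with $\kappa=2k+\frac12$. This proves Theorem 1(1).

### Power points

Take $\ell_n=(bn)^{-1/(\kappa+1)}$. After decreasing $\alpha$, the definition of a power point gives (15) with the following models.

| Type | $\rho_*(u)$ | $\zeta_*(u)$ for $u<0$ |
|---|---|---|
| interior | $\lvert u\rvert^\kappa$ | $0$ |
| hard | $u^\kappa1_{u>0}$ | $\infty$ |
| soft | $u^\kappa1_{u>0}$ | $\pi\lvert u\rvert^{\kappa+1}/(\kappa+1)$ |

In each case $\zeta_*=0$ for $u\ge0$. Theorem 10 now gives all of Theorem 1 except the convergence of the extreme particles.

At a hard or soft point, (1) shows that $\lambda_1^{(n)}>-n^\sigma$ except with probability $e^{-n^c}$. Use Proposition 6(b) as in Section 4, this time with $L=\varepsilon^{-1/8}$ in (16). For $n\le n'\le2n$ and $|t|\le n^\sigma$, we obtain
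$$\mathbb P(\lambda_1^{(n')}\le t)\le e^{n^{-c}}\,\mathbb P(\lambda_1^{(n)}\le t)+e^{-n^c}.$$
The same holds with the two probabilities exchanged. Dyadic iteration gives, for large $n$ and all $n'\ge n$,
$$\tfrac12\mathbb P(\lambda_1^{(n)}\le t)-e^{-n^c}\le\mathbb P(\lambda_1^{(n')}\le t)\le2\,\mathbb P(\lambda_1^{(n)}\le t)+e^{-n^c}.\tag{17}$$
Taking $t=-n^\sigma$ shows that no particle escapes to $-\infty$. Since $\Xi$ has infinitely many points, the ordered particles converge jointly. This completes the proof of Theorem 1. ∎

### The tail

Put $\mathcal I(s)=\pi s^{\kappa+1}/(\kappa+1)$, and take $n=\lceil s^{K'}\rceil$ with $K'$ a large constant. The soft expansion gives $n\zeta(x_*-u\ell_n)=\mathcal I(u)+O(1)$ for $s\le u\le s^2$. For $s^2\le u\le r_*/\ell_n$, the same quantity is at least $\mathcal I(u)/2\ge\mathcal I(s)$.

Apply (1) to this whole range, and (2) to $s\le u\le s+1/n$. We get
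$$\log\mathbb P(\lambda_1^{(n)}\le-s)=-\beta\mathcal I(s)+O(\log s).$$
For $K'$ large, $s\le n^\sigma$ and $e^{-n^c}$ is negligible compared with this probability. Letting $n'\to\infty$ in (17) proves Theorem 3. ∎

**Remark.** At a soft point with $\kappa=2k+\frac12$, the operator proposed in [KRV] is
$$-\frac{d^2}{dx^2}+x^{1/(2k+1)}+\frac2{\sqrt\beta}\,x^{-k/(2k+1)}B'(x),$$
with $B$ a Brownian motion. On a normalized bump supported in $[1,1+s^{-1/2}]$, its quadratic form is Gaussian, with mean $O(s)$ and variance of order $\sqrt s$. Its ground state energy is therefore below $-s$ with probability at least $e^{-Cs^{3/2}}$.

By Theorem 3, the true tail exponent is $2k+\frac32$. So Baslingker's tail obstruction [Ba] holds for every $\beta>0$ and every $k\ge1$: the universal limit exists, but no affine rescaling of it is the spectrum of this operator.
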